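\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\les}{\lesssim}
\newcommand{\R}{{\mathbb R}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calJ}{{\mathcal J}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\uK}{\underline K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\begin{document}

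\title[Superradiant instability of Kerr]
{Superradiant instability of the Kerr black hole for massive fields and in Kaluza-Klein theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent A classical theorem of Whiting~\cite{Wh} says that the wave equation $\Box h=0$ has no exponentially growing modes outside a sub-extremal Kerr black hole. Its solutions in fact decay, see Dafermos-Rodnianski-Shlapentokh-Rothman~\cite{DRS}. The opposite is expected once the field has a mass $\mu>0$. On a Ricci-flat spacetime, massive fields of spin $s=0,1,2$ obey the Klein-Gordon, Proca, and Fierz-Pauli equations
\begin{equation}\label{eq:fields}
\begin{aligned}
s=0:&\quad (\Box-\mu^2)h=0,\\
s=1:&\quad (\Box-\mu^2)h_\alpha=0,\quad \nabla^\alpha h_\alpha=0,\\
s=2:&\quad (\Box-\mu^2)h_{\alpha\beta}+2R_{\alpha\gamma\beta\delta}h^{\gamma\delta}=0,\quad \nabla^\alpha h_{\alpha\beta}=0,\quad \tr h=0,
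\end{aligned}
\end{equation}
where $\Box=\nabla^\alpha\nabla_\alpha$. We prove that all three have exponentially growing solutions, for every mass and on every rotating sub-extremal Kerr spacetime. It follows that the product of such a spacetime with a circle of any radius is a linearly unstable solution of the vacuum Einstein equations.

The conjectured instability goes back to the ``black hole bomb'' of Press-Teukolsky~\cite{PT} and to Damour-Deruelle-Ruffini~\cite{DDR}. A wave $e^{-i\omega t+im\phi}$ is amplified by a horizon of angular velocity $\Omega$ if $0<\omega<m\Omega$, and it cannot escape to infinity if $\omega<\mu$. For $s=0$, growth rates were computed formally by Zouros-Eardley~\cite{ZE} and Detweiler~\cite{Det}. The rigorous result closest to ours is due to Shlapentokh-Rothman~\cite{SR}, who constructed growing Klein-Gordon modes for an open set of masses. His modes bifurcate from real ones with $\omega=m\Omega<\mu$, so the mass is produced by the argument and cannot be prescribed. Related scalar results for other potentials and backgrounds are in Moschidis~\cite{Mos} and Dold~\cite{Dold}.

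For higher spin, the evidence known to us is formal or numerical. The Proca equation was separated by Frolov-Krtou\v s-Kubiz\v n\'ak-Santos~\cite{FKKS}, who computed unstable modes. For $s=2$ no separation of variables is known. This case was studied by expansions in Brito-Cardoso-Pani~\cite{BCP} and Brito-Grillo-Pani~\cite{BGP}, and numerically by Dias-Lingetti-Pani-Santos~\cite{DLPS}.

The case $s=2$ also governs gravitational perturbations of black strings, that is, of products of a black hole with a circle. Gregory-Laflamme~\cite{GL} found that the Schwarzschild string is unstable if the circle is long. A direct proof was given by Collingbourne~\cite{Col}, and Hollands-Wald~\cite{HW} obtained a long-wave criterion which allows rotation. None of this applies to short circles, which are the ones relevant to Kaluza-Klein theory. Marolf-Palmer~\cite{MP} and Cardoso-Lemos~\cite{CL} proposed that rotating strings suffer from a second, superradiant instability. We know of no earlier proof of it for gravitational perturbations.

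Our setting is the following.

\begin{defn}\label{def:kerr}
Let $0<a<M$, let $r_+$ be the larger root of $D(r)=r^2-2Mr+a^2$, and put $\rho^2=r^2+a^2\cos^2\theta$. The {\em Kerr exterior} is $\calM=\R_v\times[r_+,\infty)\times S^2$ with the metric $g$ given by
\begin{equation}\label{eq:kerr}
\rho^2g^{-1}=D\partial_r^2+2a\partial_r\partial_\phi+g_{S^2}^{-1}
+2(r^2+a^2)\partial_v\partial_r+2a\partial_v\partial_\phi+a^2\sin^2\theta\,\partial_v^2 .
\end{equation}
Its boundary is the future event horizon, and $\Omega=a/(r_+^2+a^2)$. Fix a smooth $\Theta(r)$ with $1\le\Theta'\le (r^2+a^2)/D$, with equality on the left for $r\le 3M$ and on the right for $r\ge4M$. We use the coordinates
\[ t=v-\Theta(r),\qquad x=r(\sin\theta\cos\phi,\sin\theta\sin\phi,\cos\theta). \]
The level sets of $t$ are spacelike. A {\em mode} with frequency $\omega\in\mathbb C$ and azimuthal number $m\in\mathbb Z$ is a symmetric covariant tensor field $h$ with $\mathcal L_{\partial_\phi}h=imh$, whose components in these coordinates are $e^{-i\omega t}u(x)$ with $u\in H^N(\{r>r_+\})$ for all $N$.
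\end{defn}

\noindent In particular, modes are smooth up to the horizon and have finite energy. Here is our main result.

\begin{thm}\label{thm1}
Let $0<a<M$, $\mu>0$, and $s\in\{0,1,2\}$. For every sufficiently large integer $m$, the system \eqref{eq:fields} has a nonzero mode solution with azimuthal number $m$ and a frequency $\omega_m$ such that
\[ \Im\omega_m>0. \]
As $m\to\infty$ one has $\Im\omega_m=O(m^{-N})$ for every $N$, and
\begin{equation}\label{eq:bohr}
\omega_m=\mu-\frac{M^2\mu^3}{2(m-s+1)^2}+O(m^{-4}).
\end{equation}
\end{thm}

Negative $a$ is covered by the reflection $\phi\to-\phi$. Formula \eqref{eq:bohr} is the hydrogen-like law predicted for small $M\mu$ in \cite{Det}, \cite{BGP}, but we need no smallness of $M\mu$ or of $a$. The mode should be pictured as a particle on a circular Kepler orbit of radius $r\sim m^2$, with its spin parallel to the axis. It reaches the horizon only by tunneling, which explains why the growth is so slow.

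The case $s=2$ has the following consequence for the Einstein equations.

\begin{thm}\label{thm2}
Let $0<a<M$, and let $\calN$ be any closed Ricci-flat Riemannian manifold of positive dimension. The vacuum Einstein equations, linearized at the product metric $\bg$ on $\calM\times\calN$, have infinitely many linearly independent real solutions $\bh$ with the following properties. Each is smooth up to the horizon and has finite Sobolev norms of all orders on the level sets of $t$. For each there is $\gamma>0$, and for every $r_1>r_+$ there is $c>0$, such that
\[ \sup_{t=T,\ r\le r_1}\ \sum_{j\le2}|\partial^j(\bh+\mathcal L_X\bg)|\ge c\,e^{\gamma T} \]
for all $T$ and all smooth vector fields $X$.
\end{thm}

Here $\partial^j$ denotes all spacetime derivatives of order $j$, taken with respect to $(t,x)$ and the connection of $\calN$. Thus no choice of gauge removes the growth. The theorem applies to circles, flat tori and Calabi-Yau manifolds, however small. By contrast, the product of Minkowski space with a circle is nonlinearly stable, see Huneau-Stingo-Wyatt~\cite{HSW}. Both of our theorems are linear statements. We do not treat $a=M$, and we give no lower bound on $\Im\omega_m$ other than its positivity.

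Let us outline the proof. The frequencies \eqref{eq:bohr} approach the threshold $\mu$ of the continuous spectrum, where the slowly decaying tail of the potential is not a small perturbation. Schlag-Soffer-Staubach~\cite{SSS} met this difficulty for the Schr\"odinger evolution on surfaces with conic ends. They perturb around the zero energy equation in one region and around an exactly solvable model of the tail in another, and glue the results where the regions overlap. Our argument has a similar structure. Near the black hole we perturb around the zero frequency scalar wave operator
\begin{equation}\label{eq:L0}
L_0=\partial_rD\partial_r+2iam\,\partial_r-\Lambda,\qquad \Lambda=-\Delta_{S^2},
\end{equation}
and far from it we perturb around the Coulomb operator $-\Delta-2M\mu^2/r$, which is analogous to the Bessel operator of \cite{SSS}. Since our equations do not separate, we glue solution operators instead of Jost solutions. The outcome is a holomorphic function $W$ which plays the role of the Wronskian, and whose zero is $\omega_m$. This step resembles the construction of shape resonances in Helffer-Sj\"ostrand~\cite{HS}. The coupling between tensor components is not small near the black hole. We absorb it by commuting many times with $\partial_r$, a global version of the red-shift commutation of Dafermos-Rodnianski~\cite{DR}; see also Vasy~\cite{V} and Warnick~\cite{War}.

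No expansion in powers of $1/m$ can detect the sign of $\Im\omega_m$. We obtain it from the conserved symplectic current of linearized gravity, see Crnkovi\'c-Witten~\cite{CW}. In a gauge adapted to the horizon its flux has a sign, as in \cite{HW} and Green-Hollands-Ishibashi-Wald~\cite{GHIW}. Finally, we show that a mode with zero flux vanishes to infinite order at the horizon, by an expansion in the spirit of Moncrief-Isenberg~\cite{MI}. A Carleman estimate of the type found by Mazzeo~\cite{Maz} then shows that it vanishes everywhere.

\section{The proofs of Theorems~\ref{thm1} and~\ref{thm2}}

\noindent We fix $M,a,\mu,s$ and take $m$ large. Unless stated otherwise, constants do not depend on $m$ or on $\omega$, which will satisfy $|\omega-\mu|<1$. We write $O(m^{-\infty})$ for a quantity that is $O(m^{-N})$ for every $N$.

At first we ignore the trace and divergence conditions in \eqref{eq:fields}. To recover them later, we consider symmetric tensors of every rank $s'\le s$. Let $\Box_L=\Box$ in ranks $0$ and $1$, and let $\Box_Lh_{\alpha\beta}=\Box h_{\alpha\beta}+2R_{\alpha\gamma\beta\delta}h^{\gamma\delta}$ in rank $2$. Define $P=P(\omega)$ on components by
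\[ (\mu^2-\Box_L)(e^{-i\omega t}u)=e^{-i\omega t}Pu. \]
The vector $u(x)$ of components carries the standard Hermitian norm. On components, $-i\mathcal L_{\partial_\phi}$ acts as $J=-i\partial_\phi+\Sigma$, where $\Sigma$ is a constant Hermitian matrix with integer eigenvalues in $[-s',s']$. Its eigenvalue $s'$ is simple, with eigenvector $(dx^1+i\,dx^2)^{\otimes s'}$. The operator $P$ commutes with $J$, and {\em all our function spaces are understood to be restricted to $Ju=mu$}. Put
\[ n=m-s+1. \]
The part of $u$ on which $\Sigma=j$ contains only spherical harmonics of degree at least $m-j$. Therefore
\begin{equation}\label{eq:barrier}
\Lambda\ge n(n-1)\ge m^2/4 .
\end{equation}

We need two descriptions of $P$. Its principal part comes from the first three terms of \eqref{eq:kerr}. It is scalar, and it is elliptic for $r>2M$, where $\partial_t$ is timelike. Substituting $\partial_\phi=im-i\Sigma$ in the term $2a\partial_r\partial_\phi$ gives
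\begin{equation}\label{eq:inner}
-\rho^2Pu=L_0u+Bu .
\end{equation}
Here $B$ is a first order operator which commutes with $J$. Its matrix coefficients are smooth, analytic for $r<3M$, polynomial in $\omega$, and independent of $m$.

For $r\ge4M$, on the other hand,
\[ \rho^2g^{-1}=D\partial_r^2+2a\partial_r\partial_\phi+g_{S^2}^{-1}-\frac{4Mar}{D}\partial_t\partial_\phi-\Big(\frac{(r^2+a^2)^2}{D}-a^2\sin^2\theta\Big)\partial_t^2 . \]
So $g^{00}=-1-2M/r+O(r^{-2})$, $g^{0j}=O(r^{-2})$ and $g^{ij}=\delta^{ij}+O(r^{-1})$, and each derivative gains a factor $r^{-1}$. The Christoffel symbols are $O(r^{-2})$, and hence
\begin{equation}\label{eq:outer}
P=-\partial_ig^{ij}\partial_j+\mu^2-\omega^2-\frac{2M\omega^2}{r}+O(r^{-2})\nabla+O(r^{-2}).
\end{equation}
Until Corollary~\ref{cor:mode}, $\nabla$ is the Euclidean gradient.

We begin with the far region. Set $Z=M\mu^2$ and $\Gamma=Z^2n^{-3}$, and parametrize the frequency by
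\[ \omega=\big(\mu^2-Z^2n^{-2}-\zeta\big)^{1/2},\qquad |\zeta|<\Gamma/4 . \]
With $H_0=-\Delta-2Z/r+Z^2n^{-2}$, formula \eqref{eq:outer} reads $P=H_0+\zeta+\calR$. Since $\mu^2-\omega^2=O(n^{-2})$, for $u,w\in H^1_0(r>4M)$ we have
\begin{equation}\label{eq:R}
|\la\calR u,w\ra|\les\int\nu(u)\nu(w)\,dx,\qquad \nu(u):=r^{-1/2}|\nabla u|+(r^{-1}+n^{-2})|u| .
\end{equation}

Recall that the negative spectrum of $-\Delta-2Z/r$ on $\R^3$ consists of the eigenvalues $-Z^2/p^2$, $p\ge1$, and that the $p$-th eigenspace contains each spherical harmonic of degree less than $p$ once. Hence $H_0\ge0$ on our space. If $s'=s$, its kernel is spanned by the $L^2$-normalized function
\[ \psi_0=c_n(x^1+ix^2)^{n-1}e^{-Zr/n}(dx^1+i\,dx^2)^{\otimes s}. \]
If $s'<s$ there is no kernel, and we put $\psi_0=0$. The rest of the spectrum lies above $Z^2(n^{-2}-(n+1)^{-2})\ge\Gamma$. In both cases, therefore,
\begin{equation}\label{eq:gap}
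q(u):=\la H_0u,u\ra+\Gamma|\la u,\psi_0\ra|^2\ge\Gamma\|u\|_2^2 .
\end{equation}

Let $r_n=n^2/(16Z)$. Choose smooth radial cut-offs with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\les n^{-2}$, such that $\chi_1=1$ for $r\le r_n$ and $\chi_2=1$ for $r\ge2r_n$. Put $\psi=\chi_2\psi_0$.

\begin{lem}\label{lem:coulomb}
One has $\|\psi-\psi_0\|_{H^1}=O(m^{-\infty})$, and for $u\in H^1(\R^3)$
\begin{equation}\label{eq:coulomb}
\|\nabla u\|_2^2+n^{-2}\|u\|_2^2\les n\,q(u),\qquad \int_{r<r_n}|\nabla u|^2\,dx\les q(u).
\end{equation}
\end{lem}

\begin{proof}
If $s'=s$, the variable $\lambda=2Zr/n$ has density $\lambda^{2n}e^{-\lambda}/(2n)!$ under $|\psi_0|^2dx$. On each sphere the mean of $|\nabla\psi_0|^2$ is at most $C(1+\lambda^{-2})$ times that of $|\psi_0|^2$. Since $r\le2r_n$ means $\lambda\le n/4$, the first claim follows from Stirling's formula.

By \eqref{eq:barrier}, $\|u/r\|_2\les n^{-1}\|\nabla u\|_2$. Thus
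\[ \int\frac{2Z}{r}|u|^2\,dx\le\tfrac12\|\nabla u\|_2^2+Cn^{-2}\|u\|_2^2, \]
which together with \eqref{eq:gap} gives the first bound in \eqref{eq:coulomb}. On the support of $\chi_1$ we have $2Z/r\le n(n-1)/(2r^2)$. Hence, by \eqref{eq:barrier} and $H_0\ge0$,
\[ \tfrac12\|\nabla(\chi_1u)\|_2^2\le\sum_{i=1,2}\la H_0\chi_iu,\chi_iu\ra\le\la H_0u,u\ra+Cn^{-4}\|u\|_2^2\les q(u). \qedhere \]
\end{proof}

We remove the approximate kernel of $P$ by passing to
\[ \widetilde Pu=Pu+\Gamma\la u,\psi\ra\psi . \]
Note that $\widetilde P=P$ if $s'<s$.

\begin{lem}\label{lem:outer}
There is $R\ge4M$, independent of $m$, with the following property. For large $m$ and every $f\in L^2(r>R)$, the equation $\widetilde Pw=f$ has a unique solution $w=G_+f$ in $H^1_0(r>R)$. The operator $G_+$ is holomorphic in $\zeta$, and
\begin{equation}\label{eq:G+}
\|G_+f\|_{H^1}\les m^3\|f\|_2,\qquad \Big\|G_+(\Gamma\psi)-\frac{\Gamma}{\Gamma+\zeta}\psi\Big\|_{H^1}\les m^{-1}.
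\end{equation}
\end{lem}

\begin{proof}
Extend $u\in H^1_0(r>R)$ by zero. By \eqref{eq:coulomb} and \eqref{eq:barrier},
\begin{equation}\label{eq:nu}
\int_{r<r_n}\nu(u)^2\,dx\les(R^{-1}+n^{-2})q(u),\qquad\int_{r>r_n}\nu(u)^2\,dx\les n^{-1}q(u),
\end{equation}
with constants independent of $R$. Moreover $|\zeta|\|u\|_2^2\le q(u)/4$, and replacing $\psi_0$ by $\psi$ changes $q(u)$ by $O(m^{-\infty})q(u)$. So by \eqref{eq:R} we can fix $R$ such that for all large $m$
\[ \Re\la\widetilde Pu,u\ra\ge\tfrac12q(u)\gtrsim n^{-3}\|u\|_{H^1}^2 . \]
The Lax-Milgram lemma gives $G_+$ and the first bound. As the inverse of a holomorphic family, $G_+$ is holomorphic.

Let $w=G_+(\Gamma\psi)-\Gamma(\Gamma+\zeta)^{-1}\psi$. By Lemma~\ref{lem:coulomb}, $\widetilde P\psi=(\Gamma+\zeta)\psi+\calR\psi$ up to $O(m^{-\infty})$ in $H^{-1}$, and $q(\psi)\les n^{-3}$. Since $\psi$ is supported in $r\ge r_n$, the bounds \eqref{eq:R} and \eqref{eq:nu} yield
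\[ q(w)\les n^{-1}q(\psi)^{1/2}q(w)^{1/2}+O(m^{-\infty})q(w)^{1/2}. \]
Thus $q(w)\les n^{-5}$ and $\|w\|_{H^1}^2\les n^{-2}$.
\end{proof}

From now on $R$ is fixed, and $m$ is so large that $r_n>7R$. We turn to the region near the black hole. Let $\chi_0(r)$ be a cut-off which equals $1$ for $r\le6R$ and $0$ for $r\ge7R$. We shall invert $L_0+\chi_0B$ on all of $r\ge r_+$.

In the next two statements, $\|\cdot\|$ is the norm of $L^2([r_+,\infty)\times S^2,dr\,d\vartheta)$, where $d\vartheta$ is the area element of $S^2$. We write $u_j=\partial_r^ju$ and
\[ E_j^2=\|r^{j+1}u_{j+1}\|^2+\|r^j\Lambda^{1/2}u_j\|^2 . \]
Let $\calX$ consist of those $u$ which are smooth on $r\ge r_+$ and for which every $E_j$ is finite. Let $\Pi$ be either the identity or the projection onto the spherical harmonics up to some degree.

\begin{lem}\label{lem:inner}
Let $m$ be large. Suppose that $u\in\calX$ solves $(L_0+\Pi\chi_0B)u=f$, where $f$ is smooth and supported in $R\le r\le6R$. Then for every $N$ and $r_1$
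\[ \sum_{j\le N}E_j+\|u\|_{H^N(r<r_1)}\le C_{N,r_1}\|f\|_{H^{N'}} . \]
The numbers $N'$ and $C_{N,r_1}$ are independent of $m,\omega,\Pi$. The lower bound on $m$ is independent of $N,r_1,\Pi$.
\end{lem}

\begin{proof}
Differentiating the equation $j$ times in $r$ gives
\begin{equation}\label{eq:comm}
Du_{j+2}+\big((j+1)D'+2iam\big)u_{j+1}-\Lambda u_j=F_j,
\end{equation}
where $F_j=\partial_r^jf-j(j+1)u_j-\Pi\partial_r^j(\chi_0Bu)$. Write $B$ in terms of $\partial_r$ and the rotation fields, and use Leibniz' rule and $\Lambda\ge1$. This shows that
\begin{equation}\label{eq:Fj}
\|r^jF_j\|\le C_*E_j+C_j\Big(\|f\|_{H^j}+\sum_{i<j}E_i\Big).
\end{equation}
The term $C_*E_j$ bounds $\|r^j\chi_0Bu_j\|$, so {\em $C_*$ does not depend on $j$}.

Pair \eqref{eq:comm} with $r^{2j+1}u_{j+1}$, take real parts, and integrate by parts in $r$. The term with $2iam$ drops out. The boundary term at infinity is bounded by $r$ times an integrable function, so it tends to zero along a sequence. Since $D(r_+)=0$ and $rD'-D=r^2-a^2$, we obtain
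\begin{align*}
\Re\iint r^{2j+1}F_j\cdot\overline{u_{j+1}}\,dr\,d\vartheta
={}&\big(j+\tfrac12\big)\iint r^{2j}\big[(r^2-a^2)|u_{j+1}|^2+|\Lambda^{1/2}u_j|^2\big]\,dr\,d\vartheta\\
&+\tfrac12r_+^{2j+1}\int_{S^2}|\Lambda^{1/2}u_j(r_+)|^2\,d\vartheta .
\end{align*}
Hence $c_0\,jE_j\le\|r^jF_j\|$, where $c_0=1-a^2/r_+^2>0$. Fix $j_0$ with $c_0j_0\ge C_*+1$. Then \eqref{eq:Fj} implies
\begin{equation}\label{eq:high}
E_j\le C_j\Big(\|f\|_{H^j}+\sum_{i<j}E_i\Big)\qquad\text{for all } j\ge j_0 .
\end{equation}

For $j<j_0$ we use the size of $m$. By \eqref{eq:barrier},
\[ m\|r^{j+1}u_{j+1}\|\le2E_{j+1},\qquad m\|r^j\Lambda^{1/2}u_j\|\le2\|r^j\Lambda u_j\| . \]
The first of these and \eqref{eq:comm} give $\|r^j\Lambda u_j\|\les E_{j+1}+\|r^jF_j\|$. Consequently
\[ \sum_{j<j_0}E_j\les m^{-1}\Big(\|f\|_{H^{j_0}}+\sum_{j\le j_0}E_j\Big). \]
Together with \eqref{eq:high} for $j=j_0$, this gives $\sum_{j\le j_0}E_j\les\|f\|_{H^{j_0}}$ for large $m$. Now \eqref{eq:high} bounds every higher $E_j$, with no further condition on $m$.

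It remains to gain angular derivatives. Let $\|u\|_{j,p}$ be the sum over $i\le j$ of the $L^2$ norms of $\Lambda^{p/2}u_i$ on $r<r_1$. We have bounded $\|u\|_{j,1}$ for all $j$. Solving the equation for $\Lambda u$ and using $m\le2\Lambda^{1/2}$, we find for $p\ge1$ that
\[ \|u\|_{j,p+1}\le C_{j,p,r_1}\big(\|u\|_{j+2,p}+\|f\|_{H^{j+p}}\big). \]
Induction on $p$ finishes the proof.
\end{proof}

\begin{cor}\label{cor:inner}
For large $m$ and every smooth $f$ supported in $R\le r\le6R$, there is a unique $u=G_-f\in\calX$ with $(L_0+\chi_0B)u=-\rho^2f$. It is holomorphic in $\omega$, it solves $Pu=f$ for $r\le6R$, and
\[ \|G_-f\|_{H^N(r<6R)}\le C_N\|f\|_{H^{N'}} . \]
\end{cor}

\begin{proof}
In view of Lemma~\ref{lem:inner} and \eqref{eq:inner}, only existence and holomorphy need proof. Let $\Pi$ have finite rank $d$. Then
\begin{equation}\label{eq:galerkin}
(L_0+\Pi\chi_0B)u=-\Pi\rho^2f,\qquad u=\Pi u,
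\end{equation}
is a system of $d$ second order ordinary differential equations.

The homogeneous system has a regular singular point at $r_+$. Let $B^r$ be the coefficient of $\partial_r$ in $B$. By \eqref{eq:comm}, the recursion for $u_{j+1}(r_+)$ involves the matrix
\[ (j+1)D'(r_+)+2iam+\Pi B^r(r_+)\Pi, \]
which is invertible for all $j$ once $2am>\sup|B^r(r_+)|$. The Frobenius method thus gives a $d$-dimensional space of solutions which are analytic at $r_+$. For $r\ge7R$ the system decouples. The equation for degree $l$ has a regular singular point at infinity, with solutions behaving like $r^l$ and $r^{-l-1}$. The decaying ones form a second $d$-dimensional space.

A solution in both spaces lies in $\calX$, and so vanishes by Lemma~\ref{lem:inner}. Hence the Wronskian of the two spaces is nonzero, and variation of constants solves \eqref{eq:galerkin} in $\calX$, holomorphically in $\omega$.

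Now let $d\to\infty$. By Lemma~\ref{lem:inner}, these solutions are bounded in $C^\infty$ on compact sets, and each $E_j$ is bounded. Every limit point lies in $\calX$ and solves the full equation. By uniqueness the whole sequence converges, and the limit is holomorphic by Vitali's theorem.
\end{proof}

Both $G_+$ and $G_-$ invert $P$ on the shell $R<r<6R$. They can be glued because solutions are very small there.

\begin{lem}\label{lem:overlap}
Let $U'\Subset U\Subset\{r>2M\}$ be fixed open shells. If $Pu=0$ in $U$, then $\|u\|_{H^N(U')}\le C_Nm^{-N}\|u\|_{L^2(U)}$ for all $N$.
\end{lem}

\begin{proof}
The operator $P$ is elliptic on $\overline U$, and its coefficients do not involve $m$. Hence $\|u\|_{H^{2N}(U')}\le C_N\|u\|_{L^2(U)}$. Now use $m^Nu=J^Nu$.
\end{proof}

\begin{lem}\label{lem:glue}
Let $m$ be large and $|\zeta|<\Gamma/4$, and write $H^\infty=\bigcap_NH^N(r>r_+)$.

\noindent {\rm (i)} If $s'<s$, then $P$ is injective on $H^\infty$.

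\noindent {\rm (ii)} If $s'=s$, there is $u\in H^\infty$, holomorphic in $\zeta$ with values in $L^2$, such that $\widetilde Pu=\Gamma\psi$ and, for every $N$,
\begin{equation}\label{eq:u}
\Big\|u-\frac{\Gamma}{\Gamma+\zeta}\psi\Big\|_{H^1}\les m^{-1},\qquad\|u\|_{H^N(r<2R)}=O(m^{-\infty}).
\end{equation}
\end{lem}

\begin{proof}
Take radial cut-offs $\chi_\pm$ such that $\chi_+=0$ for $r\le2R$ and $\chi_+=1$ for $r\ge3R$, while $\chi_-=1$ for $r\le4R$ and $\chi_-=0$ for $r\ge5R$.

(i) If $Pu=0$, then $\chi_\pm u=G_\pm[P,\chi_\pm]u$ by uniqueness. The bounds on $G_\pm$ and Lemma~\ref{lem:overlap} give $\|u\|_2\le O(m^{-\infty})\|u\|_2$. So $u=0$.

(ii) For $f\in L^2$ supported in $r\ge4R$, put
\[ f_1=-[P,\chi_+]G_+f,\qquad Gf=\chi_+G_+f+\chi_-G_-f_1,\qquad Tf=[P,\chi_-]G_-f_1 . \]
Since $PG_+f=0$ for $R<r<4R$, Lemmas~\ref{lem:outer} and~\ref{lem:overlap} show that $f_1$ is smooth, with all Sobolev norms $O(m^{-\infty})\|f\|_2$. By Corollary~\ref{cor:inner} the same is true of $\chi_-G_-f_1$ and of $Tf$. These expressions are holomorphic in $\zeta$.

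On the support of $\psi$ we have $\chi_+=1$ and $\chi_-=0$. Therefore $\widetilde PGf=f+Tf$. As $Tf$ is again supported in $r\ge4R$, we may use a Neumann series to define
\[ f=(1+T)^{-1}\Gamma\psi,\qquad u=Gf . \]
Then $f-\Gamma\psi=-Tf$ is $O(m^{-\infty})$ in every Sobolev norm, and \eqref{eq:u} follows from \eqref{eq:G+}. Finally, on $r\ge R$ the operator $P$ is uniformly elliptic, and its coefficients are bounded with all derivatives. Hence $u\in H^\infty$.
\end{proof}

\begin{cor}\label{cor:mode}
For large $m$, the system \eqref{eq:fields} has a nonzero mode solution $h=e^{-i\omega t}u$ whose frequency satisfies \eqref{eq:bohr}. Moreover, for every $N$,
\begin{equation}\label{eq:mode}
\|u-\psi\|_{H^1}\les m^{-1},\qquad\|u\|_{C^N(r\le2R)}=O(m^{-\infty}).
\end{equation}
\end{cor}

\begin{proof}
The function $u$ of Lemma~\ref{lem:glue} satisfies $Pu=\Gamma W(\zeta)\psi$, where
\[ W(\zeta):=1-\la u,\psi\ra=\frac{\zeta}{\Gamma+\zeta}+O(m^{-1}). \]
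By Rouch\'e's theorem, $W$ has a zero in $|\zeta|<\Gamma/8$. At this zero $\zeta=O(\Gamma/m)=O(m^{-4})$, which gives \eqref{eq:bohr} and \eqref{eq:mode}. On a Ricci-flat spacetime $\Box_L$ commutes with the trace and the divergence. So $\tr h$ and $\dv h$, where defined, are modes of rank less than $s$ which are annihilated by $\mu^2-\Box_L$. They vanish by part (i) of Lemma~\ref{lem:glue}.
\end{proof}

We now determine the sign of $\Im\omega$. To treat the three spins at once, we view $h$ as a gravitational perturbation of $\calM\times\R^3_z$, with the metric $\bg=g+dz^2$. From here on $\nabla$ and $\Box$ refer to $\bg$, and vectors are identified with one-forms. Put
\[ \bh=e^{i\mu z_1}\times\begin{cases}h&s=2,\\ 2^{-1/2}(h\otimes dz_2+dz_2\otimes h)&s=1,\\ 2^{-1/2}\,h\,(dz_2\otimes dz_3+dz_3\otimes dz_2)&s=0.\end{cases} \]
By \eqref{eq:fields},
\begin{equation}\label{eq:lift}
\Box_L\bh=0,\qquad\dv\bh=0,\qquad\tr\bh=0,\qquad\bh(\partial_{z_1},\cdot)=0 .
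\end{equation}
Write $\hat k=k-\frac12(\tr k)\bg$ and $\pi(\xi)_{\alpha\beta}=\nabla_\alpha\xi_\beta+\nabla_\beta\xi_\alpha$, and let $\Ric'$ be the linearized Ricci operator. At any Ricci-flat metric one has the standard identities
\begin{equation}\label{eq:ric}
2\Ric'(k)=-\Box_Lk+\pi(\dv\hat k),\qquad\Ric'(\pi(\xi))=0,\qquad\dv\widehat{\pi(\xi)}=\Box\xi .
\end{equation}
In particular, $\Ric'(\bh)=0$.

We need some geometry of the horizon $\calH=\{r=r_+\}$ in $\calM\times\R^3$. On $\calH$ the Killing field $K=\partial_t+\Omega\partial_\phi$ is null, and
\begin{equation}\label{eq:K}
\rho^2\nabla r=(r_+^2+a^2)K,\qquad\nabla_KK=\kappa K,\qquad\kappa=\frac{r_+-M}{r_+^2+a^2}>0 .
\end{equation}
The map $AX=\nabla_XK$ is skew. On $T\calH$ the form $\bg(AX,X')$ is also symmetric, since $K$ is normal to $\calH$, so it vanishes there. Thus $A$ maps $T\calH$ onto $\R K$, and $\calE=T\calH\cap\ker A$ is a spacelike complement of $K$ in $T\calH$. Let $\uK$ be the null vector in the plane $\calE^\perp$ with $\bg(K,\uK)=1$. Then
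\[ AK=\kappa K,\qquad A\uK=-\kappa\uK,\qquad A|_\calE=0 . \]

The function $y=-\bg(K,K)/(2\kappa)$ satisfies $\nabla y=K$ on $\calH$, so it is a defining function near $\calH$. Since $Ky=0$ and $\nabla y-K=O(y)$, we have $\bg(\nabla y,\nabla y)=2\kappa y+O(y^2)$. Since $\Box K=0$, we have $\Box y=\kappa^{-1}\tr A^2=2\kappa$ on $\calH$. It follows that for every smooth tensor field $b$ and every $j\ge1$
\begin{equation}\label{eq:indicial}
\Box(y^jb)=2j\,y^{j-1}(\nabla_K+j\kappa)b+O(y^j).
\end{equation}

Call a tensor field {\em equivariant} if it transforms like $\bh$ under the flows of $\partial_t,\partial_\phi,\partial_{z_1},\partial_{z_2},\partial_{z_3}$. These flows preserve $K,\uK,\calE$ and $y$. An equivariant field given along $\calH$ will be extended by Lie transport along $\partial_r$, followed by a fixed radial cut-off supported close to $\calH$. For equivariant $b$ we have $\mathcal L_Kb=-i\sigma b$, where
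\[ \sigma=\omega-m\Omega,\qquad\Re\sigma\le-1\quad\text{for large } m. \]
Hence
\begin{equation}\label{eq:nablaK}
(\nabla_Kb)(X_1,X_2,\dots)=-i\sigma\,b(X_1,X_2,\dots)-\sum_jb(\dots,AX_j,\dots).
\end{equation}
The eigenvalues of $A$ on $\calH$ are real. So $\nabla_K+j\kappa$ acts on equivariant fields along $\calH$ as an {\em invertible} bundle map. For an equivariant one-form $\xi$, formula \eqref{eq:nablaK} also gives
\begin{equation}\label{eq:piK}
\pi(\xi)(K,X)=-i\sigma\,\xi(X)-2\xi(AX)+X\big(\xi(K)\big),\qquad X\in T\calH .
\end{equation}

\begin{lem}\label{lem:gauge}
There is an equivariant one-form $\xi$, supported near $\calH$, such that $\bk=\bh+\pi(\xi)$ satisfies
\begin{equation}\label{eq:gauge}
\bk(K,\cdot)=\bk(\uK,\cdot)=0,\qquad\tr\bk=0\qquad\text{on }\calH .
\end{equation}
At $t=0$, the form $\xi$ and each of its derivatives are $O(m^{-\infty})$.
\end{lem}

\begin{proof}
Define $\xi_1$ along $\calH$ by $\xi_1(\uK)=0$ and
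\[ \xi_1(K)=\frac{\bh(K,K)}{2(i\sigma+\kappa)},\qquad\xi_1(X)=\frac{\bh(K,X)+X(\xi_1(K))}{i\sigma}\quad(X\in\calE). \]
By \eqref{eq:piK}, the tensor $\bh_1=\bh+\pi(\xi_1)$ satisfies $\bh_1(K,X)=0$ for $X\in T\calH$. Next, for any one-form $\eta$,
\begin{equation}\label{eq:yeta}
\pi(y\eta)=K\otimes\eta+\eta\otimes K\qquad\text{on }\calH,
\end{equation}
and this vanishes on $T\calH\times T\calH$. Take $\eta(X)=-\bh_1(\uK,X)$ for $X\in T\calH$, and $\eta(\uK)=-\frac12\bh_1(\uK,\uK)$. Then $\xi=\xi_1+y\eta$ gives the first two conditions in \eqref{eq:gauge}. The bound on $\xi$ follows from \eqref{eq:mode}.

For the trace, let $k$ be the real or the imaginary part of $\bk$. Since $k(K,\cdot)=0$ on $\calH$, this hypersurface is null for $\bg+\varepsilon k$, with the same normal $K$. Its null second fundamental form is $\frac\varepsilon2\mathcal L_Kk$, and its expansion is $\frac\varepsilon2K(\tr k)+O(\varepsilon^2)$. The terms of order $\varepsilon$ in the Raychaudhuri equation read
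\[ (K-\kappa)K(\tr k)=-2\Ric'(k)(K,K)=0 . \]
Thus $i\sigma(i\sigma+\kappa)\tr\bk=0$ on $\calH$, as desired.
\end{proof}

By \eqref{eq:gauge}, along $\calH$ the tensor $\bk$ lives on the spacelike bundle $\calE$. So $|\bk|_\calE^2:=\overline{\bk}{}^{\alpha\beta}\bk_{\alpha\beta}$ is nonnegative on $\calH$, and it vanishes only where $\bk$ does.

\begin{lem}\label{lem:flux}
There is a real number $Q=\mu+O(m^{-1})$ such that
\begin{equation}\label{eq:flux}
2Q\,\Im\omega=(r_+^2+a^2)(m\Omega-\Re\omega)\int_{S^2}|\bk|_\calE^2\Big|_{t=0,\ r=r_+}\,d\vartheta .
\end{equation}
\end{lem}

\begin{proof}
Put
\[ C_{\gamma\alpha\beta}=\tfrac12(\nabla_\alpha\bk_{\beta\gamma}+\nabla_\beta\bk_{\alpha\gamma}-\nabla_\gamma\bk_{\alpha\beta}),\qquad p=\tfrac12\nabla\tr\bk,\qquad\Upsilon=\dv\hat\bk . \]
Then $\nabla_\gamma\bk_{\alpha\beta}=C_{\alpha\beta\gamma}+C_{\beta\alpha\gamma}$ and $\Upsilon_\gamma=C_{\gamma\alpha}{}^\alpha$. Moreover,
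\[ \nabla_\gamma C^\gamma{}_{\alpha\beta}-\nabla_\alpha p_\beta=\Ric'(\bk)_{\alpha\beta}=0 . \]
These identities give
\[ \nabla_\gamma\Big(\overline{\hat\bk}{}^{\alpha\beta}C^\gamma{}_{\alpha\beta}-\overline{\hat\bk}{}^{\gamma\alpha}p_\alpha\Big)
=2\overline C{}^{\alpha\beta\gamma}C_{\gamma\alpha\beta}-\overline p_\gamma\Upsilon^\gamma-\overline\Upsilon{}^\gamma p_\gamma . \]
The right-hand side is real, because $C$ is symmetric in its last two indices. Hence the current
\[ \calJ^\gamma=-2\Im\Big(\overline{\hat\bk}{}^{\alpha\beta}C^\gamma{}_{\alpha\beta}-\overline{\hat\bk}{}^{\gamma\alpha}p_\alpha\Big) \]
is divergence free. It is independent of $z$, proportional to $e^{2t\Im\omega}$, and integrable in $x$. The volume element is $\rho^2\,dt\,dr\,d\vartheta\,dz$. Integrating the divergence over $r\ge r_+$ at $t=0$, we get
\[ 2Q\,\Im\omega=\int_{S^2}\rho^2\calJ^r\Big|_{r=r_+}d\vartheta,\qquad Q:=\iint\rho^2\calJ^t\,dr\,d\vartheta . \]

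We first compute the boundary term. Since $\bk(K,\cdot)=0$ on $\calH$, we can write $\bk(K,\cdot)=y\eta$ near $\calH$. Then
\[ 2K^\gamma C_{\gamma\alpha\beta}=\pi(y\eta)_{\alpha\beta}-\mathcal L_K\bk_{\alpha\beta} . \]
By \eqref{eq:gauge} and \eqref{eq:yeta}, on $\calH$ we therefore have
\[ K_\gamma\calJ^\gamma=\Im\big(\overline\bk{}^{\alpha\beta}\mathcal L_K\bk_{\alpha\beta}\big)=-\Re\sigma\,|\bk|_\calE^2 . \]
In view of \eqref{eq:K}, this is the right-hand side of \eqref{eq:flux}.

Next, $\calJ^t$ is a quadratic expression, with bounded coefficients, in the components of $\bk$ and their first derivatives. By \eqref{eq:mode} and Lemma~\ref{lem:gauge}, we change $Q$ by $O(m^{-1})$ if we drop $\xi$ and replace $u$ by $\psi$. On the support of $\psi$ we may also replace $\bg$ by the flat metric, at a cost $O(m^{-2})$. The resulting tensor is trace free and has no $dt$ components, so for it $\calJ^t=\Re\omega\,|\psi|^2$. Hence $Q=\mu+O(m^{-1})$.
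\end{proof}

This shows that $0\le\Im\omega=O(m^{-\infty})$. The next two lemmas rule out $\Im\omega=0$. In them $m$ is fixed, and constants may depend on it.

\begin{lem}\label{lem:flat}
If $\bk=0$ on $\calH$, then $u$ vanishes to infinite order at $r=r_+$.
\end{lem}

\begin{proof}
We work near $\calH$ and write $\bk=\bh+\pi(\xi)=yb$. We shall modify $\xi$ several times by equivariant terms, always keeping $\bk=0$ on $\calH$.

\medskip
\underline{Step 1:} We can arrange that $b(K,K)=0$ on $\calH$.

\medskip
For an equivariant function $w$, the tensor
\[ \pi(wK-y\,dw)=dw\otimes(K-dy)+(K-dy)\otimes dw-2y\nabla^2w \]
vanishes on $\calH$. Its $(K,K)$ component is
\[ -4\kappa y\,Kw-2y(K^2w-\kappa Kw)+O(y^2)=2i\sigma(\kappa-i\sigma)\,yw+O(y^2). \]
So it suffices to add $wK-y\,dw$ to $\xi$, with $w=-b(K,K)/(2i\sigma(\kappa-i\sigma))$.

\medskip
\underline{Step 2:} After this change, $\Box\xi=0$ on $\calH$.

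\medskip
By \eqref{eq:lift} and \eqref{eq:ric}, the one-form $\Upsilon=\dv\hat\bk$ equals $\Box\xi$, and
\begin{equation}\label{eq:boxk}
\Box_L\bk=\pi(\Upsilon).
\end{equation}
Using \eqref{eq:indicial}, we find on $\calH$ that
\begin{equation}\label{eq:onH}
\Upsilon=b(K,\cdot)-\tfrac12(\tr b)K,\qquad 2(\nabla_K+\kappa)b=\pi(\Upsilon).
\end{equation}
Let $X,X'\in\calE$. The first equation gives $\Upsilon(K)=0$ and $\Upsilon(X)=b(K,X)$. By \eqref{eq:nablaK} and \eqref{eq:piK}, the $(K,X)$ component of the second equation is
\[ -2i\sigma\Upsilon(X)=-i\sigma\Upsilon(X). \]
Thus $\Upsilon$ annihilates $T\calH$, and so it is a multiple of $K$ along $\calH$. Since $AX=AX'=0$, this implies $\pi(\Upsilon)(X,X')=0$. The $(X,X')$ component of the second equation now reads $(\kappa-i\sigma)b(X,X')=0$. Therefore $\tr b=2b(K,\uK)$, and the first equation in \eqref{eq:onH} gives $\Upsilon(\uK)=0$.

\medskip
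\underline{Step 3:} $\bh=O(y^{N-1})$ for every $N$.

\medskip
Suppose that $\Box\xi=O(y^j)$ with $j\ge1$. By \eqref{eq:indicial} and the invertibility of $\nabla_K+(j+1)\kappa$, we can add a term $y^{j+1}\eta$ to $\xi$ and achieve $\Box\xi=O(y^{j+1})$. This preserves $\bk=O(y)$. After finitely many steps $\Box\xi=O(y^{N+1})$, and then $\Box_L\bk=O(y^N)$ by \eqref{eq:boxk}.

If $\bk=y^jb_j$ with $1\le j\le N$, then \eqref{eq:indicial} forces $b_j=0$ on $\calH$. By induction, $\bk=O(y^{N+1})$.

Finally we use the mass. By the last identity in \eqref{eq:lift},
\[ \bk(\partial_{z_1},\partial_{z_1})=2i\mu\,\xi(\partial_{z_1}),\qquad\bk(\partial_{z_1},\cdot)=i\mu\,\xi+d\big(\xi(\partial_{z_1})\big). \]
Since $\mu\ne0$, it follows that $\xi=O(y^N)$. Hence $\bh=\bk-\pi(\xi)=O(y^{N-1})$.
\end{proof}

\begin{lem}\label{lem:carleman}
If $u$ is smooth on $r\ge r_+$, solves $Pu=0$, and vanishes to infinite order at $r=r_+$, then $u=0$.
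\end{lem}

\begin{proof}
Let $\varsigma(r)=\int_r^\infty D^{-1}\,dr'$, which tends to $+\infty$ logarithmically as $r\to r_+$. A dot denotes $\partial_\varsigma=-D\partial_r$, and norms are taken in $L^2(d\varsigma\,d\vartheta)$. Let $V=D\Lambda$, so that $\dot V=-D'V\le-D'(r_+)V$. By \eqref{eq:inner},
\begin{equation}\label{eq:ode}
\ddot u-Vu=-D(2iam\,\partial_r+B)u .
\end{equation}

Fix $r_1>r_+$ and a compactly supported radial cut-off $\chi$ which equals $1$ for $r\le r_1$. For $\tau\ge1$ put $U=\chi u$ and $w=e^{\tau\varsigma}U$. Then $w$ and its derivatives decay faster than any exponential as $\varsigma\to\infty$. With $S=\partial_\varsigma^2+\tau^2-V$, integration by parts gives
\begin{align*}
\|e^{\tau\varsigma}(\ddot U-VU)\|^2&=\|Sw-2\tau\dot w\|^2=\|Sw\|^2+4\tau^2\|\dot w\|^2-2\tau\la\dot Vw,w\ra,\\
\tau^2\|w\|^2&=\la Sw,w\ra+\|\dot w\|^2+\la Vw,w\ra .
\end{align*}
The first line controls $\|Sw\|^2+\tau\|\dot w\|^2+\tau\la Vw,w\ra$. By the second line it also controls $\tau^3\|w\|^2$. Hence
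\[ \tau\Big(\|e^{\tau\varsigma}U\|^2+\|e^{\tau\varsigma}\dot U\|^2+\|e^{\tau\varsigma}V^{1/2}U\|^2\Big)\les\|e^{\tau\varsigma}(\ddot U-VU)\|^2 \]
uniformly in $\tau$.

By \eqref{eq:ode}, the right-hand side is at most a constant times the bracket on the left, plus $Ce^{2\tau\varsigma(r_1)}$ from the derivatives of $\chi$. Thus $\|e^{\tau(\varsigma-\varsigma(r_1))}U\|$ stays bounded as $\tau\to\infty$. This forces $u=0$ for $r<r_1$, and $r_1$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take the nonzero mode of Corollary~\ref{cor:mode}, which satisfies \eqref{eq:bohr}. By Lemmas~\ref{lem:flat} and~\ref{lem:carleman}, the tensor $\bk$ of Lemma~\ref{lem:gauge} does not vanish identically on $\calH$. So the integral in \eqref{eq:flux} is positive. It is also $O(m^{-\infty})$, by \eqref{eq:mode} and Lemma~\ref{lem:gauge}. For large $m$ we have $Q\ge\mu/2$ and $m\Omega>\Re\omega$. Hence $0<\Im\omega=O(m^{-\infty})$.
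\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Choose a real function $Y$ on $\calN$ with $-\Delta_\calN Y=\mu^2Y$, $\mu>0$, and $\int_\calN Y^2=1$. Let $h$ be a mode from Theorem~\ref{thm1} with this mass and $s=2$, and put
\[ \bh=Y\Re h,\qquad\gamma=\Im\omega_m . \]
On $\calM\times\calN$ the tensor $\bh$ is trace free and divergence free, and $\Box_L\bh=0$. By \eqref{eq:ric} it solves the linearized Einstein equations. Different values of $m$ give linearly independent solutions.

We recover $\Re h$ from $\bh$ in a gauge invariant way. Let Greek indices refer to $\calM$, and the index $I$ to $\calN$. For a symmetric two-tensor $k$ on the product, define tensors on $\calM$ by
\[ \eta_\alpha=\mu^{-2}\int_\calN\Big(k_{\alpha I}\nabla^IY+\tfrac12Y\nabla_\alpha k^I{}_I\Big),\qquad
\mathcal I(k)_{\alpha\beta}=\int_\calN Yk_{\alpha\beta}-\pi(\eta)_{\alpha\beta}. \]
If $k=\mathcal L_X\bg$, integration by parts on $\calN$ gives $\eta_\alpha=\int_\calN YX_\alpha$, and so $\mathcal I(k)=0$. Consequently
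\[ \mathcal I(\bh+\mathcal L_X\bg)=\Re h\qquad\text{for every } X. \]

The components of $h$ and $\overline h$ belong to different eigenspaces of $J$, and are therefore orthogonal on each sphere. So the $L^2$ norm of $\Re h$ on $\{t=T,\ r\le r_1\}$ equals $2^{-1/2}e^{\gamma T}\|u\|_{L^2(r<r_1)}$. The last factor is positive by Lemma~\ref{lem:carleman}. Since $\mathcal I$ involves at most two derivatives and its coefficients do not depend on $t$, the theorem follows.
\end{proof}

\end{document}
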